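\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{defn}[subsection]{Definition}
\newcommand{\on}{\operatorname}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\BA}{\mathbb{A}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CJ}{\mathcal{J}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CY}{\mathcal{Y}}
\newcommand{\fI}{\mathfrak{I}}
\newcommand{\fQ}{\mathfrak{Q}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fZ}{\mathfrak{Z}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\ev}{\on{ev}}
\newcommand{\gr}{\on{gr}}
\newcommand{\Kos}{\on{Kos}}
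\newcommand{\Mbar}{\overline{M}}

\begin{document}
\title{Arc schemes and quantum K-theory of projective varieties.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

The quantum cohomology of a projective variety $X$ is expected to be a semi-infinite cohomology of its loop space. Arkhipov and Kapranov \cite{AK} proved an algebro-geometric form of this for toric Fano varieties. They also proposed a loop space for an arbitrary $X=\on{Proj}A$. It is built from the scheme $\Lambda^0X=\on{Proj}A^{[[t]]}$ of nonzero formal arcs in the cone $Y=\on{Spec}A$, which is embedded into itself by multiplication by $t$. This scheme is singular in general, and its relation to the Gromov--Witten theory of $X$ was left open.

We establish such a relation, in K-theory, for every smooth projective $X$. The curves of $X$ turn out to be recorded in the singularities of $\Lambda^0X$. Let $H_d(u,q)$ be the Hilbert--Samuel series of the arc scheme at the arcs $t^dx$, $x\in Y-\{0\}$, where $q$ keeps track of loop rotation. We show that $H_d/H_0$ is a rational function. Theorem \ref{main} says that
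$$(1-q)\sum_{d\ge0}Q^d\,\frac{H_d(u,q)}{H_0(u,q)}\bigg|_{u=1}$$
is the value of Givental's K-theoretic $J$-function at a point which can be read off from the same expression. The theorem also covers sheaves on $\Lambda^0X$. It identifies a Floer K-group of the loop space with the quantum K-theory of $X$ at that point, including the product (Corollary \ref{floer}). It follows that Hilbert--Samuel functions determine all genus $0$ Gromov--Witten invariants with algebraic insertions (Corollary \ref{coh}).

For example, let $X=P^{N-1}$ and $P=\CO(-1)$. Then
$$H_d=\prod_{j\ge-d}(1-uPq^{-j})^{-N},$$
and we obtain the series $\sum Q^d\prod_{j=1}^d(1-Pq^j)^{-N}$. Its difference equation comes from the Koszul complex of the self-embedding, and gives the relation $(1-P)^N=Q$ at $q=1$.

The idea of dividing contributions of different fixed components of a loop space is due to Givental \cite{G1}. It was developed for toric varieties and their complete intersections in \cite{Vl}, \cite{Ir}. For flag varieties, quantum K-theory was related to zastava spaces and semi-infinite flags by Braverman--Finkelberg \cite{BF} and Kato \cite{Ka}. Budur \cite{Bu} has recently proposed a formal-loop model for the symplectic cohomology of affine varieties. The work closest to ours is the theory of quasimaps \cite{CKM}, \cite{CK1}, \cite{Zh}, and especially the K-theoretic mirror theorem of Zhang and Zhou \cite{ZZ}. That theory needs a presentation of $X$ as a quotient of an affine local complete intersection. For the cone $Y$ this means that $X$ is a weighted complete intersection. Otherwise the usual obstruction theory of quasimaps is not perfect.

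Our main step is to construct virtual structure sheaves on quasimaps to an arbitrary cone. We remove the global obstructions by a formal thickening, as in \cite{LT}, and keep the classical structure sheaf at the base points. The product structure behind this is a variant of the formal arc theorem of Grinberg--Kazhdan and Drinfeld \cite{GK}, \cite{Dr}. We then compare with stable maps by non-abelian localization in the manner of \cite{TW}, \cite{HL}. Stephens \cite{St} has applied non-abelian localization to a single quasimap wall for $P^N$. Light points are borrowed from \cite{CK2}.

\section{Quantum K-theory (after Givental and Lee).}

\subsection{Notation.}
Let $X$ be a smooth connected projective variety over $\CC$, let $L$ be an ample line bundle, and put $P=L^{-1}$. Let
$$A=\bigoplus_{k\ge0}H^0(X,L^k),\qquad Y=\on{Spec}A,\qquad Y^\circ=Y-\{0\}.$$
Then $Y^\circ\to X$ is a $\CC^*$-torsor. We write the scaling action as $\lambda\cdot x$. The cotangent bundle of $Y^\circ$ descends to a bundle $\Omega$ on $X$ of rank $r=\dim Y$. Homogeneous generators of $A$ give an embedding $Y\subset V=\bigoplus_{a\ge1}V_a$, where $V_a$ has weight $a$.

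We denote by $K(X)$ the Grothendieck group of coherent sheaves, so that $K(X\times B\CC^*)=K(X)[q^{\pm1}]$. We put $\lambda_{-u}(F)=\sum(-u)^i\Lambda^iF$. Direct images are always derived.

Fix $\ell\ge0$ and variables $\epsilon_1,\dots,\epsilon_\ell$ with $\epsilon_i^2=0$. A {\em type} is a pair $\tau=(d,S)$ with $d\ge0$ and $S\subset\{1,\dots,\ell\}$. We write $Q^\tau=Q^d\prod_{i\in S}\epsilon_i$.

\subsection{The $J$-function.}
Let $\Mbar_{1+n}(d)$ be the stack of genus $0$ stable maps to $X$ of $L$-degree $d$ with markings $p_0,\dots,p_n$. It carries cotangent line bundles $\psi_i$ and the virtual structure sheaf $\CO^{vir}$ of \cite{Lee}. We use that $\CO^{vir}$ is the alternating sum of the homotopy sheaves of the derived stack of maps \cite{MR}.

An {\em input} is a series $\bt=\sum_{\tau\ne0}Q^\tau\bt_\tau$ with $\bt_\tau\in K(X)[q^{\pm1}]$. Represent the $\bt_\tau$ by perfect complexes, and let $\bt(\psi_i)$ be the pullback of $\bt$ under $(\ev_i,\psi_i)$. The symmetric group $\fS_n$ acts on $\bt(\psi_1)\otimes\dots\otimes\bt(\psi_n)$ with the Koszul sign rule. The resulting equivariant class depends only on $\bt$, and sums of inputs expand by the binomial formula. Put
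$$\langle\psi_0^j;\bt\rangle=\sum_{d,n}Q^d\,\ev_{0*}\bigl(\CO^{vir}\otimes\psi_0^j\otimes\bt(\psi_1)\otimes\dots\otimes\bt(\psi_n)\bigr)^{\fS_n}.$$
The permutation-equivariant $J$-function \cite{G7} is
$$\CJ(\bt)=1-q+\bt+\sum_{j\ge0}q^j\langle\psi_0^j;\bt\rangle .$$

For $v\in K(X)[q^{\pm1}][[Q]]$, let $\partial_v\CJ(\bt)$ be the coefficient of a new square-zero variable $\epsilon$ in $\CJ(\bt+\epsilon v)$. These derivatives form the {\em quantum difference module} $\CT(\bt)$. The quotient $\CT/(1-q)\CT$ is the quantum K-group at $\bt$, with the product $\partial_v\CJ*\partial_w\CJ=(1-q)\partial_v\partial_w\CJ$, see \cite{GT}, \cite{G7}.

Let $\Phi$ be a rational function of $q$ whose denominator has invertible lowest and highest coefficients. We write $\Phi^0$ and $\Phi^\infty$ for its expansions at $0$ and $\infty$. Its Laurent polynomial part is $[\Phi]_+=\Phi^0_{<0}+\Phi^\infty_{\ge0}$, where the subscripts select powers of $q$.

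\subsection{Passage to cohomology.}
Put $q=e^{-z}$ and apply the Chern character. For power series $v_i$ in $q-1$ with coefficients in $K(X)_{\mathbb Q}$, let
$$C_{d,n}(v_1,\dots,v_n)=\ev_{0*}\Bigl([\Mbar_{1+n}(d)]^{vir}\cap\frac{\on{td}(T^{vir}-\ev_0^*T_X)\prod_i\on{ch}v_i(\psi_i)}{1-q\on{ch}\psi_0}\Bigr).$$
The following is \cite[Theorem 1(i)]{G10}.

\begin{prop}\label{fake}
The coefficients of $\CJ(\bt)$ are rational in $q$. The expansion of $\on{ch}\CJ(\bt)$ at $q=1$ equals
$$1-q+\on{ch}\mathbf r+\sum_{d,n}\frac{Q^d}{n!}\,C_{d,n}(\mathbf r,\dots,\mathbf r),$$
where $1-q+\mathbf r$ is the regular part of the expansion of $\CJ(\bt)$.\qed
\end{prop}

\section{Hilbert series of the arc scheme.}

\subsection{Local series.}
The arc scheme $L^0Y=\on{Spec}A^{[[t]]}$ has coordinates $a[n]$, for $a\in A$ and $n\ge0$, given by $a(\gamma(t))=\sum a[n]t^n$. We put $\Lambda^0X=\on{Proj}A^{[[t]]}$, where $\deg a[n]=\deg a$.

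By a {\em module} we mean a finitely generated graded $A$-module $\CM$ with a second grading by submodules, called the weight. Equivalently, it is a coherent sheaf on $[Y/\CC^*]\times B\CC^*$. It has a class $[\CM]\in K(X)[q^{\pm1}]$, and such classes generate this group. Fix modules $\CM_1,\dots,\CM_\ell$.

For $\tau=(d,S)$ consider the section
$$\sigma:Y^\circ\to Y^\circ\times L^0Y\times\BA^S,\qquad x\mapsto(x,\,t^d\cdot x,\,0).$$
Let $\fI$ be its ideal, and let $y_i$ be the coordinates on $\BA^S$. Modulo any power of $\fI$, the point $\gamma(y_i)\in Y$ is well defined. Let $N$ be the tensor product, over $i\in S$, of the pullbacks of $\CM_i$ under $\gamma(y_i)$. Both operations are underived, and $N=\CO$ if $S$ is empty.

Loop rotation, corrected by a scaling, fixes $\sigma$. Explicitly, for $a\in A_k$ the function $a[n]$ has weight $q^{kd-n}$, and $y_i$ has weight $q$. An element of degree $k$ in $\CM_i$ has its own weight multiplied by $q^{kd}$.

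The weights of $\fI^jN/\fI^{j+1}N$ are bounded above. Each weight space is a coherent sheaf on $Y^\circ$ which descends to $X$. So we can form the Hilbert--Samuel series
$$H_\tau(u,q)=\sum_{j\ge0}u^j\,[\fI^jN/\fI^{j+1}N]\ \in\ K(X)((q^{-1}))[[u]].$$
Since $Y^\circ$ is smooth, $H_0=\prod_{j\ge0}\lambda_{-uq^{-j}}(\Omega)^{-1}$.

\begin{prop}\label{rational}
The series $H_\tau/H_0$ is the quotient of an element of $K(X)[u,q^{\pm1}]$ by a finite product of factors $1-uP^aq^j$ with $j\ge1$.
\end{prop}

This is proved in \ref{local}.

\begin{defn}
We put $I_\tau=(H_\tau/H_0)|_{u=1}$ and $I=\sum_\tau Q^\tau I_\tau$. For $S$ empty we write $I_d$.
\end{defn}

\subsection{Sheaves on $\Lambda^0X$.}\label{sheaves}
A module $\CM$ gives a rotation-equivariant sheaf $\CF_\CM$ on $\Lambda^0X$, by pullback under $\gamma(0)$. For an equivariant sheaf $\CF$, put $\CF$ in place of $N$ in the above construction, with $S$ empty. Denote the resulting series by $I(\CF)=\sum Q^dI_d(\CF)$, whenever it is defined. We have
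\begin{equation}\label{translation}
I_d(\CF_{\CM_1})=(1-q)\,I_{(d,\{1\})}.
\end{equation}
Indeed, the substitution $\gamma(t)\mapsto\gamma(t+y_1)$ is the identity modulo $y_1$, so it preserves $\fI$. It carries $\gamma(0)$ to $\gamma(y_1)$. Hence the two Hilbert--Samuel series differ by the factor $1-uq$.

\section{Self-embeddings and the Floer K-group.}

Let $E:\Lambda^0X\to\Lambda^0X$ be the closed embedding $\gamma\mapsto t\cdot\gamma$. The ind-scheme $\Lambda X$ of \cite{AK} is obtained by inverting $E$. The map $E$ takes $t^{d-1}\cdot x$ to $t^d\cdot x$ and matches the weights at these two arcs. Therefore
\begin{equation}\label{operators}
I(E_*\CF)=Q\,I(\CF),\qquad I(\CF(-1))=Pq^{Q\partial_Q}I(\CF).
\end{equation}

\begin{defn}
The Floer K-group $KF(\Lambda^0X)$ is the $Q$-adic closure of the group generated by the series $I(E^a_*\CF_\CM)$, for all $a\ge0$ and all modules $\CM$. We put $KF(\Lambda X)=KF(\Lambda^0X)[Q^{-1}]$.
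\end{defn}

The definitions of $I$ and $KF$ involve no moduli spaces of curves. Our main result is the following.

\begin{thm}\label{main}
Let $X$ be any smooth projective variety, $L$ any ample line bundle, and $\CM_1,\dots,\CM_\ell$ any modules. Put $\Phi=(1-q)(I-1)$ and $\bt=[\Phi]_+$. Then
$$(1-q)\,I=\CJ(\bt).$$
\end{thm}

Here the left side is expanded at $q=0$. The equality holds over $K(X)$, with integer coefficients. Let $\bt^0$ be the value of $\bt$ at $\epsilon_i=0$. It depends only on $(X,L)$.

\begin{cor}\label{floer}
{\rm(a)} We have $KF(\Lambda^0X)=\CT(\bt^0)$. The self-embedding acts as the Novikov variable $Q$, and $\CO(-1)$ acts as $Pq^{Q\partial_Q}$.

{\rm(b)} Modulo $(1-q)\CT(\bt^0)$ the quantum product is given by
$$I(\CF_{\CM_1})*I(\CF_{\CM_2})=(1-q)^2\sum_dQ^dI_{(d,\{1,2\})}.$$
In particular, $I(\CF_\CM)*I(\CO(k))=I(\CF_\CM(k))$.
\end{cor}

Thus the quantum product is computed by placing two sheaves at two points of the disc and letting the points collide, as in the fusion product of \cite{FL}.

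\begin{proof}
Take the coefficient of $\epsilon_1$ in the theorem and use \eqref{translation}. This gives $I(\CF_{\CM_1})=\partial_v\CJ(\bt^0)$ with $v=[\CM_1]+O(Q)$. Such elements $v$ topologically generate $K(X)[q^{\pm1}][[Q]]$ over $\mathbb Z[[Q]]$. Also $\partial_v\CJ(\bt^0)\equiv v$ modulo $Q$. With \eqref{operators} this proves (a).

The coefficient of $\epsilon_1\epsilon_2$ in $\CJ(\bt)$ is $\partial_{v_1}\partial_{v_2}\CJ(\bt^0)$ plus an element of $\CT(\bt^0)$. Multiplying by $1-q$ gives the formula in (b). If $\CM_2=A(k)$, the variable $y_2$ only contributes a factor $1/(1-q)$, which gives the last assertion.
\end{proof}

\begin{cor}\label{coh}
{\rm(a)} Every genus $0$ descendant Gromov--Witten invariant of $X$ with algebraic insertions, in a given numerical class of curves, is determined by the series $I$ for suitable $L$ and $\CM_i$.

{\rm(b)} Let $X$ be Fano and $L=-K_X$. The limits
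$$e_d=\lim_{q\to1}(1-q)^d\on{rk}I_d(q)$$
exist, and the quantum period of $X$ is $e^{-e_1Q}\sum_de_dQ^d$.
\end{cor}

The rank of $I_d$ involves only the local ring of $L^0Y$ at one very general arc $t^d\cdot x$.

\begin{proof}
Apply Proposition \ref{fake} to $(1-q)I$. The series $\mathbf r$ is determined by $I$ and has no term of type $0$. Its coefficient at $\epsilon_i$ is $[\CM_i]+O(Q)$.

(a) The coefficient of $Q^d\epsilon_1\cdots\epsilon_n$ contains $C_{d,n}([\CM_1],\dots,[\CM_n])$. All other terms $C_{d',n'}$ in it have $d'<d$, or $d'=d$ and $n'<n$. By induction and multilinearity, all the $C_{d,n}$ are determined.

Choose $L$ so that the given numerical class is the only effective one of its degree $d$. Give $z$ degree $1$ and $H^{2i}$ degree $i$. For subvarieties $Z_i\subset X$ take $v_i=[\CO_{Z_i}](q-1)^{k_i}$. The lowest degree term of $C_{d,n}(v_1,\dots,v_n)$ is then
$$\ev_{0*}\Bigl([\Mbar_{1+n}(d)]^{vir}\cap\frac{\prod_i\ev_i^*[Z_i]\,c_1(\psi_i)^{k_i}}{z-c_1(\psi_0)}\Bigr).$$

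(b) Take $\ell=0$. By the virtual dimension formula, $C_{d',n}$ has degree at least $1-d'-n$. If it contributes to the coefficient of $Q^d$, then $d'+n\le d$, with equality only if every insertion is the $Q^1$-coefficient of $\mathbf r$. Let $c$ be the rank of this coefficient at $q=1$.

It follows that $\on{ch}I_d$ has degree at least $-d$. Its parts of degree $-d$ sum to the cohomological $J$-function at $cQ\cdot1$. By the string equation this is $e^{cQ/z}$ times the small $J$-function. The quantum period is the $H^0$-component of the small $J$-function at $z=1$. It has no linear term, so $c=e_1$.
\end{proof}

\section{Virtual structure sheaves on quasimaps.}

\subsection{Quasimaps.}
A {\em quasimap} of type $(d,S)$ consists of:
\begin{itemize}
\item a marked prestable curve $C$ of genus $0$, with a line bundle $\CL$ of degree $d$;
\item a section $f$ of the associated bundle $\CY\to C$ with fiber $Y$, which is nonzero at the nodes, at the markings, and generically on each component;
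\item {\em light points} $y_i\in C$, $i\in S$, which are smooth and unmarked but may coincide.
\end{itemize}
The zeros of $f$ are called {\em base points}. Let $\fQ$ be the stack of quasimaps. For a smooth scheme $W$ carrying a family $(C,\CL)$ of marked curves with line bundles, let $\fQ_W$ be the $W$-scheme of pairs $(f,y)$. The $\fQ_W$ with $W$ smooth over the stack of pairs $(C,\CL)$ cover $\fQ$. We shrink $W$ in the \'etale topology when needed.

\subsection{Charts.}
A {\em cut} over $W$ consists of:
\begin{itemize}
\item a section $p$ of the smooth unmarked locus of $C$;
\item a neighborhood $U$ of $p$, with an equation $s$ of $p$ and a trivialization of $\CL$;
\item an open set $Y'\subset W\times Y^\circ$, with an \'etale $W$-morphism $\xi:Y'\to W\times\CC^r$;
\item an integer $m\ge0$.
\end{itemize}
For nilpotent vectors $\eta_1,\dots,\eta_m$, the formula $\xi\mapsto\xi+\sum\eta_js^{-j}$ defines an automorphism of $(U-p)\times_WY'$ which is the identity modulo the $\eta_j$. We use it to glue $U\times_WY'$ to $\CY|_{C-p}$.

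A {\em chart} is a finite set of disjoint cuts. Let $\eta$ denote all their parameters. Gluing at each cut gives a locally trivial formal deformation $\CY_\eta\to C$ of an open part of $\CY$.

Let $T$ be the functor of points $(w,\eta,f,y)$, where $f$ is a section of $\CY_\eta$ and the light points avoid the cuts. Modulo each power of $(\eta)$ it is representable by restriction of scalars \cite{Ol}. Modulo $(\eta)$ it is an open subscheme of $\fQ_W$. So $T$ is a noetherian formal scheme. We stress that it is a classical, underived one.

Each light point maps $T$ to $[Y/\CC^*]\times B\CC^*$ by $(f(y_i),T^*_{y_i}C)$. Let $N$ be the underived tensor product of the pullbacks of the $\CM_i$, $i\in S$.

Let $\Theta$ be the relative tangent sheaf of $\CY_\eta\to C$, a coherent sheaf. Let $\Sigma$ be the sum of the markings and the light points. The chart is {\em versal} at a point of $\fQ_W$ if the polar parts $s^{-j}\partial/\partial\xi_i$, $1\le j\le m$, at all the cuts span $H^1(C,f^*\Theta(-\Sigma))$. This is an open condition. It holds if each component carries a cut and the integers $m$ are large, since the complement of the cuts is then affine.

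An {\em enlargement} of a chart is obtained by adding cuts or increasing the integers $m$.

\begin{lem}\label{flat}
Let $(T',N')$ come from an enlargement, possibly trivial, of a versal chart, and let $\eta'$ be the new parameters. Trivialize $\CL$ at the $n$ markings. Let $B$ be the completed local ring of $T'$ at a closed point. Let $x_1,x_2,\dots\in B$ be the list consisting of $\eta'$ and of local coordinates on $W\times(Y^\circ)^n$, pulled back by projection and evaluation.

Then there are derivations $\delta_j$ of $B$, acting compatibly on $N'\otimes B$, with $\delta_jx_j=1$ and $\delta_jx_k=0$ for $k\ne j$. Every subsequence of the $x_j$ is regular on $N'\otimes B$.
\end{lem}

\begin{proof}
A continuous derivation is an extension of the universal $B$-point to $B[\varepsilon]/(\varepsilon^2)$. The conditions prescribe the first order motion of $w$, of $\eta'$, and of the values of $f$ at the markings. The old parameters $\eta$ may move freely. We work on the formal curve $\widehat C$ over $\on{Spf}B$.

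Choose an affine open set in the smooth locus of $C$ which contains the base points and light points and avoids the cuts and markings. The first order deformation of $(C,\CL)$ is trivial there. Using a trivialization, extend $f$ and the light points constantly on this set. Away from the base points, $\CY_\eta\to C$ is smooth along $f$. So $f$ extends locally there too, with the prescribed values at the markings.

Put $\mathcal D=\mathcal Hom(f^*\Omega_{\CY_\eta/C},\CO)$. Consider the local extensions which have the prescribed values at the markings and, near the light points, differ from the constant extension by a section of $\mathcal D(-\Sigma)$. They form a torsor under $\mathcal D(-\Sigma)$.

The map $f^*\Theta\to\mathcal D$ is an isomorphism away from the base points. Hence $H^1(\widehat C,f^*\Theta(-\Sigma))$ surjects onto $H^1(\widehat C,\mathcal D(-\Sigma))$. By versality and Nakayama's lemma, the first group is generated over $B$ by the classes of the $s^{-j}\partial/\partial\xi_i$ of the old chart. A first order change of the corresponding parameter changes the class of the torsor by this class. So a suitable motion of $\eta$ makes the torsor trivial.

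This gives $\delta_j$. It kills all functions pulled back from $Y$ by the maps $f(y_i)$, and therefore acts on $N'\otimes B$.

Regularity follows by Zariski's argument. Suppose that $x_jv=0$ and $v=x_j^kv'$. Applying $\delta_j$ to $x_j^{k+1}v'=0$ gives $(k+1)v=-x_j^{k+1}\delta_jv'$. By induction $v$ is divisible by every power of $x_j$, so $v=0$. The other derivations pass to the quotient by $x_j$, and we repeat the argument.
\end{proof}

\subsection{The sheaf $\CH$.}
For a versal chart, let $\CH_i$ be the $i$-th homology of the Koszul complex $\Kos(\eta;N)$. It is a coherent sheaf on an open part of $\fQ_W$. For an enlargement we have $N=N'/(\eta')$. By Lemma \ref{flat}, the natural map
$$\Kos(\eta,\eta';N')\to\Kos(\eta;N)$$
is a quasi-isomorphism. These maps are transitive for successive enlargements.

Any finite collection of versal charts at a point admits a further versal chart whose cuts are disjoint from all of theirs. We compare two charts through their unions with such a third chart. Passing to a fourth chart and to triple unions shows that the resulting isomorphism is independent of the third. The cocycle condition follows by using one auxiliary chart for all three comparisons.

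The construction commutes with smooth base change in $W$. So the $\CH_i$ are coherent sheaves on $\fQ$. We put $\CH=\bigoplus\CH_i[i]$. It is bounded on every substack of finite type.

\begin{prop}\label{split}
{\rm(a)} On the open substack of stable maps, the class of $\CH$ is $\CO^{vir}$.

{\rm(b)} Consider quasimaps with $k$ distinguished nodes, obtained by gluing $k+1$ marked pieces. On a finite type stack of such quasimaps, the following complexes have the same class in the Grothendieck group of coherent sheaves:
\begin{itemize}
\item the derived restriction of $\CH$ to the locus where the $k$ smoothing parameters vanish;
\item the derived restriction of the external product of the complexes $\CH$ of the pieces to the diagonal of $(X\times X)^k$.
\end{itemize}
This holds equivariantly for permutations of the pieces.
\end{prop}

\begin{proof}
(a) Without base points, the derived space of points $(w,\eta,f)$ is unobstructed by versality. So it is smooth and equal to $T$. Its derived fiber at $\eta=0$ is a chart of the derived stack of maps, and has structure sheaf $\Kos(\eta;\CO_T)$. These identifications commute with enlargements.

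(b) Charts over smooth families of curves with $k$ distinguished nodes define a complex $\CH^\partial$ on the stack in question. We compare both complexes with it.

First, a versal chart over a family which smooths the nodes restricts to a versal chart on the nodal locus. The smoothing parameters are regular on $N$ by Lemma \ref{flat}. Hence the Koszul complex of the restricted chart is the derived restriction of the original one. This gives a spectral sequence from the Tor sheaves of $\CH$ to $\CH^\partial$.

Second, take versal charts for the pieces, with the nodes counted as markings and with $\CL$ trivialized at them. Their union is versal for the glued curve, by the normalization sequence. Its module $N$ is the quotient of the completed external product of the modules of the pieces by the equations of the diagonal in $(Y^\circ\times Y^\circ)^k$. These equations are regular by Lemma \ref{flat}. This gives a spectral sequence from the homology of the second complex to $\CH^\partial$.

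From the $E^2$-page on, both spectral sequences commute with enlargements, smooth base change and permutations. So they are defined on the stack, and the classes agree.
\end{proof}

\subsection{Comparison with arcs.}\label{local}
Let $Z_\tau$ be the scheme of quasimaps of type $\tau=(d,S)$ from $P^1$, with a fixed coordinate $t$ and one marking at $\infty$. These are polynomial maps $\gamma:\BA^1\to Y$ with leading term in $Y^\circ$, up to scaling, together with light points. The leading term gives a map $Z_\tau\to X$. The lower coefficients and the light points embed $Z_\tau$ in the vector bundle $F_\tau$ on $X$ with
$$F_\tau^\vee=\bigoplus_aV_a^*\otimes P^a\,(q+q^2+\dots+q^{ad})\ \oplus\ q^{\oplus S}.$$
Here $q$ is the tangent line at $\infty$. Let $\kappa_\tau\in K(X)[q^{\pm1}]$ be the class of the derived restriction of $\CH|_{Z_\tau}$ to the zero section. The direct image of $\CH|_{Z_\tau}$ on $X$ has as its character the expansion at $q=0$ of $\kappa_\tau/\lambda_{-1}(F_\tau^\vee)$. We now prove Proposition \ref{rational}, together with the formula
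\begin{equation}\label{character}
I_\tau=\kappa_\tau/\lambda_{-1}(F_\tau^\vee).
\end{equation}

\begin{proof}
{\em The chart.} A chart which is versal with the marking is versal without it. So we may forget the marking and use a cut at $\infty$.

Let $W$ be the variety of pairs $(x,\rho)$, where $x\in Y^\circ$ and $\rho:V\to T_xY$ is a linear retraction. Then $W/\CC^*$ is a torsor under a vector bundle on $X$, and has the same K-group as $X$. Over $W$ take the constant family $(P^1,\CO(d))$. Near $\infty$ a section is written as $t^{-d}\cdot\gamma(t)$. Take the cut with $s=1/t$ and $\xi(x')=\rho(x'-x)$, which is \'etale near $x'=x$.

For large $m$ this chart is versal along the section $\sigma=(t^d\cdot x,0)$. Let $(B_m,N_m)$ be its completion along $\sigma$, and write $\fI$ again for the ideal of $\sigma$. Everything is equivariant for scaling and rotation. Write
$$\rho(t^{-d}\cdot\gamma(t)-x)=\sum_j\xi_jt^j.$$
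The vector $\xi_j$ has weight $q^{-j}$, and $\eta_j=\xi_j$ for $1\le j\le m$.

The same formula defines functions $\xi_j$ on $W\times L^0Y$. Modulo any power of $\fI$, the ring $B_m$ is the quotient of the ring of $W\times L^0Y\times\BA^S$ by the $\xi_j$ with $j>m$. Indeed, let $\gamma$ be an arc congruent to $t^d\cdot x$ modulo a nilpotent ideal, on which these functions vanish. Then $\xi(t^{-d}\cdot\gamma)$ is a Laurent polynomial. Since $\xi$ is \'etale, $t^{-d}\cdot\gamma$ is a Laurent polynomial too. So $\gamma$ is a polynomial, and is a point of the chart. The converse is clear.

{\em Stabilization.} Let $H^{(m)}$ be the Hilbert--Samuel series of $N_m$. The weights of the generators of $\fI$ are bounded above. So in a fixed $\fI$-adic degree and weight, the relations $\xi_j$ with $j>m$ play no role once $m$ is large. Thus $H^{(m)}\to H_\tau$ coefficientwise.

The derivations of Lemma \ref{flat} lower the $\fI$-adic filtration by at most one. They induce derivations of degree $-1$ on the associated graded module. By the same argument as there, the initial forms of the components of $\xi_{m+1}$ are a regular sequence on $\gr N_{m+1}$. Therefore $H^{(m)}=H^{(m+1)}\lambda_{-uq^{-m-1}}(\Omega)$. Passing to the limit, we get for large $m$
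\begin{equation}\label{finite}
H_\tau/H_0=H^{(m)}\prod_{j=0}^m\lambda_{-uq^{-j}}(\Omega).
\end{equation}

{\em Rationality.} The right side of \eqref{finite} is the Euler characteristic of the Koszul complex of the initial forms of $\xi_0,\dots,\xi_m$ on $\gr N_m$. The equations $\xi_0=\dots=\xi_m=0$ say that $\gamma$ is an untwisted quasimap with leading term $x$. They cut out the pullback of $Z_\tau$ to $W$. Hence the quotient of $\gr B_m$ by these initial forms is a quotient of $\on{Sym}F_\tau^\vee$. The Koszul homology is finitely generated over it. So \eqref{finite} is rational with denominator $\lambda_{-u}(F_\tau^\vee)$. This proves Proposition \ref{rational}.

{\em The value at $u=1$.} The weights of $F_\tau^\vee$ are positive. So in each weight this Koszul homology lives in finitely many $\fI$-adic degrees. By the Artin--Rees lemma, the spectral sequence of the $\fI$-adic filtration converges to the homology of $\Kos(\xi_0,\dots,\xi_m;N_m)$, see \cite{Se}. Weight by weight, the Euler characteristic of this complex is therefore \eqref{finite} at $u=1$.

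The homology of $\Kos(\xi_1,\dots,\xi_m;N_m)$ is the completion of $\CH$, pulled back from the space of sections to its product with $W$. On this product, $\xi_0$ restricts to a system of coordinates in the direction of $x$. So $\xi_0$ is regular on the pulled back sheaves, and the quotient is the completed pullback of $\CH|_{Z_\tau}$. This proves \eqref{character}.
\end{proof}

\section{Proof of Theorem \ref{main}.}

We compute one direct image by means of two stratifications.

\subsection{The stack.}
Call nodes and markings {\em special} points. Let $\fQ_{n,\tau}$ be the stack of quasimaps of type $\tau$ with markings $p_0,\dots,p_n$, such that every component with at most two special points has positive degree or carries a light point. It is of finite type. For an input $\bs$ and $j\ge0$ put
$$\CG_j(\bs)=\sum_{n,\tau}Q^\tau\,\ev_{0*}\bigl(\fQ_{n,\tau},\ \CH\otimes\psi_0^j\otimes\bs(\psi_1)\otimes\dots\otimes\bs(\psi_n)\bigr)^{\fS_n}.$$
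We will see that these direct images are bounded and coherent.

Let $\fP\supset\fQ_{n,\tau}$ be the analogous stack with $V$ in place of $Y$. It is smooth over the stack of marked curves with line bundles, because $\CL$ has nonnegative degree on each component.

Let $\fZ\subset\fP$ be a smooth locally closed substack with normal bundle $\nu$, and let $\CF$ be a coherent sheaf on $\fQ_{n,\tau}$. The local cohomology of $\CF$ along $\fZ$ has an exhaustive filtration with quotients
\begin{equation}\label{pieces}
\CF\otimes^L_{\CO_\fP}\CO_\fZ\otimes\on{Sym}^m\nu\otimes\det\nu\,[-\on{rk}\nu],\qquad m\ge0.
\end{equation}
Given a stratification, the direct image of $\CF$ is built by exact triangles from the direct images of its local cohomologies along the strata.

Write $\Phi=\sum_{\tau\ne0}Q^\tau\Phi_\tau$, where $\Phi_\tau=(1-q)I_\tau$, and put
$$\Phi^0=\sum a_mq^m,\qquad\Phi^\infty=\sum b_mq^m.$$
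Let $\on{Aff}$ be the automorphism group of $(P^1,\infty)$. The irreducible one-pointed quasimaps of type $\tau\neq0$ form the stack $[Z_\tau/\on{Aff}]$. On it $\psi_0=q^{-1}$.

\begin{lem}\label{defects}
Every coherent sheaf on $\fQ_{n,\tau}$ has a bounded coherent direct image on $X$. Moreover,
$$\CG_j(\bs)=b_j+\langle\psi_0^j;\ \bs+\Phi^\infty_{\ge0}\rangle.$$
\end{lem}

\begin{proof}
{\em The strata.} A {\em defect} is a point of $C$ which is a base point or carries a light point. Since $X$ is proper, near a defect we can write $f=s^e\cdot f'$, where $s$ is a local coordinate and $f'$ does not vanish. The type of the defect is the pair consisting of $e$ and the set of its light points.

We stratify $\fQ_{n,\tau}$ by the unordered list $\tau_1,\dots,\tau_k$ of types of defects. Under specialization the sum of the $e$ can only grow, and while it is constant the defects can only collide. So the strata can be ordered compatibly with closures.

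Such a stratum is cut out by a substack $\fZ\subset\fP$. It consists of the families which \'etale locally admit disjoint sections with equations $s_i$, carrying the prescribed light points, such that $f=\prod s_i^{e_i}\cdot f'$ with $f'$ nowhere zero. These sections are unique, even infinitesimally. Each is determined by a light point, or by a coordinate $f_a$ vanishing to the exact order $ae_i\ge1$. So $\fZ$ is locally closed.

Mark the defects and replace $f$ by $f'$. Set aside for now the case where $n=0$, $k=1$ and $f'$ has degree $0$. In all other cases the result is a stable map, except that a defect may sit alone on a constant tail. Each defect has at most one such tail. Hence, up to permutations of defects of equal type,
$$\fZ=M'\times[\BA^1/\CC^*]^k.$$
Here $M'$ is the smooth stack of stable maps to $[(V-\{0\})/\CC^*]$ with $1+n+k$ markings. The $i$-th coordinate smooths the node of the $i$-th tail. Intersecting with $\fQ_{n,\tau}$ replaces $M'$ by a stack $\Mbar_{1+n+k}(d')$ of stable maps to $X$, which is proper.

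{\em Finiteness.} Call $M'\times(B\CC^*)^k$ the center. Let $q_i$ be the tangent line of the $i$-th tail at its node, and let $\psi_{(i)}$ be the cotangent line of the other branch. On the center, the $i$-th coordinate has class $\psi_{(i)}q_i^{-1}$.

The stack $\fZ$ is transverse to the $k$ nodal divisors. So on the center $\nu=\bigoplus\nu_i$, where $\nu_i$ is the normal bundle to the one-defect locus in the stack of irreducible tails. Over $X$ we have
$$\nu_i^\vee=F_{\tau_i}^\vee-q_i,$$
the term $q_i$ accounting for translations.

Thus the coordinates and $\nu$ have only negative weights. The direct image to $\Mbar_{1+n+k}(d')$ takes the part of weight $0$. It is coherent for each quotient \eqref{pieces}, and vanishes for large $m$.

{\em The contribution.} Take $\CF=\CH$. By Proposition \ref{split}, its derived restriction to the center has class $\CO^{vir}\otimes\bigotimes_i\ev_{(i)}^*\kappa_{\tau_i}$, equivariantly for permutations. The class of the weight $0$ part of a coherent complex on $\fZ$ is found by restricting to the center and multiplying by the symmetric algebra on the coordinates.

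Now $\sum_m\on{Sym}^m\nu_i\otimes\det\nu_i[-\on{rk}\nu_i]$ is the expansion of $1/\lambda_{-1}(\nu_i^\vee)$ at $q_i=\infty$. By \eqref{character}, $\kappa_{\tau_i}/\lambda_{-1}(\nu_i^\vee)=\Phi_{\tau_i}$. So the $i$-th defect contributes the insertion
$$\Bigl[\Phi_{\tau_i}^\infty(q)\sum_{m\ge0}\psi_{(i)}^mq^{-m}\Bigr]_{q^0}=\bigl(\Phi^\infty_{\tau_i}\bigr)_{\ge0}(\psi_{(i)}).$$
Defects of equal type contribute tensor powers of one and the same complex, with the permutation action. By the binomial formula, the sum over $n$ and over these strata is $\langle\psi_0^j;\bs+\Phi^\infty_{\ge0}\rangle$.

In the case set aside, the stratum is $X\times B\CC^*\subset[Z_\tau/\on{Aff}]$. The same calculation applies, with no node. It gives $[q^{-j}\Phi^\infty_\tau]_{q^0}$, and these terms sum to $b_j$.
\end{proof}

A {\em leaf} is a component whose only special point is a node. Let $\fQ^\circ_{n,\tau}\subset\fQ_{n,\tau}$ be the open substack of quasimaps without leaves. Define $\CG^\circ_j(\bs)$ in the same way as $\CG_j(\bs)$, using the stacks $\fQ^\circ_{n,\tau}$ with $n\ge1$ only. In particular $\CG^\circ_j(0)=0$.

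\begin{lem}\label{leaves}
The series $\CG^\circ_j$ is well defined, and
$$\CG_j(\bs)=a_j+\CG^\circ_j(\bs-\Phi^0_{<0}).$$
\end{lem}

\begin{proof}
{\em The strata.} Stratify by the unordered list $\tau_1,\dots,\tau_k$ of types of the leaves. Under specialization the number of leaves can only grow, and while it is constant the leaves can only lose degree or light points. So these strata too can be ordered compatibly with closures.

Removing the leaves and marking their nodes produces a quasimap without leaves. Hence, up to permutations of leaves of equal type, the stratum is
$$\fQ^\circ_{n+k,\tau'}\times_{X^k}\prod_{i=1}^k[Z_{\tau_i}/\on{Aff}].$$
The corresponding substack of $\fP$ is smooth, with $\nu=\bigoplus_i\psi_{(i)}^{-1}q_i$.

{\em Finiteness.} Consider the direct image along $[Z_{\tau_i}/\on{Aff}]\to X$. We first take the direct image $G$ along the affine map $Z_{\tau_i}\to X$. We then take the weight $0$ part of the complex $G\to G\otimes q$, which computes the cohomology of the translation group.

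The weight spaces of $G$ are coherent and its weights are bounded below, while $\nu$ has positive weights. So for any coherent sheaf, the quotients \eqref{pieces} have coherent direct images on $\fQ^\circ_{n+k,\tau'}$, and these vanish for large $m$.

For $k>0$ the type $\tau'$ is smaller than $\tau$. Every coherent sheaf on $\fQ^\circ_{n,\tau}$ extends to $\fQ_{n,\tau}$. By Lemma \ref{defects} and induction on $\tau$, it therefore has a bounded coherent direct image on $X$.

{\em The contribution.} Take $\CF=\CH$, and apply Proposition \ref{split}(b) and the K\"unneth formula. By \eqref{character}, the complex $G\to G\otimes q$ of the $i$-th leaf has character $\Phi_{\tau_i}^0$. So this leaf contributes the insertion
$$\Bigl[-\Phi^0_{\tau_i}(q)\sum_{m\ge1}\psi_{(i)}^{-m}q^m\Bigr]_{q^0}=-\bigl(\Phi^0_{\tau_i}\bigr)_{<0}(\psi_{(i)}).$$
By the binomial formula, the strata with $n+k\ge1$ sum to $\CG^\circ_j(\bs-\Phi^0_{<0})$.

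For $n=k=0$ the curve is irreducible, and the stratum is $[Z_\tau/\on{Aff}]$. It gives $[q^{-j}\Phi^0_\tau]_{q^0}$, and these terms sum to $a_j$.
\end{proof}

Now take $\bs=\Phi^0_{<0}$ in both lemmas. Since $\bt=\Phi^0_{<0}+\Phi^\infty_{\ge0}$, we obtain
$$\langle\psi_0^j;\bt\rangle=a_j-b_j\qquad\text{for all }j\ge0.$$
Therefore
$$\CJ(\bt)=1-q+\sum_{j<0}a_jq^j+\sum_{j\ge0}b_jq^j+\sum_{j\ge0}(a_j-b_j)q^j=1-q+\Phi^0.$$
This is the expansion of $(1-q)I$ at $q=0$, as claimed.\qed

\section{Concluding remarks}

\subsection{Computing the series.}
Suppose that the tangent bundle of $Y^\circ$ is generated by the derivations of $A$ of degree $k_0$. Then $f^*\Theta$ is generically generated by copies of $\CO(-k_0d)$. So the chart of \ref{local} is versal for $m\ge k_0d+|S|$, and \eqref{finite} expresses $I_\tau$ through a Hilbert series in finitely many variables.

If $X=G/P$, then $f^*\Theta$ is generically generated by global sections. For an unmarked curve without light points, the empty chart is then versal. Hence $I_d$ is the character of the ring of functions on the scheme $Z_d$; compare \cite{BF}.

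As a check, take $X=P^1$ and $L=\CO(2)$. Each fiber of $Z_d\to X$ is a complete intersection of $2d$ equations in $3d$ variables, and $e_d=(2d)!/d!^3$. Corollary \ref{coh} gives
$$e^{-2Q}\sum_d\frac{(2d)!}{d!^3}Q^d=\sum_k\frac{Q^{2k}}{k!^2},$$
which is the quantum period of $P^1$.

\subsection{Relation to topological Floer cohomology.}
Our Floer group is made of sheaves on $\Lambda^0X$, compared through their localizations at the fixed components. It is not the limit of topological cohomology groups proposed in \cite{AK}, and we have not computed that limit. The comparison takes place at the input $\bt^0$, which is nonzero in general, as is usual for mirror theorems. We have also treated only algebraic insertions. It would be interesting to find a constructible sheaf on $\Lambda X$, defined for every $X$, whose cohomology gives the remaining classes.

\begin{thebibliography}{CKM}
\bibitem[AK]{AK} S. Arkhipov, M. Kapranov, Toric arc schemes and quantum cohomology of toric varieties, arXiv:math/0410054.
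\bibitem[BF]{BF} A. Braverman, M. Finkelberg, Semi-infinite Schubert varieties and quantum K-theory of flag manifolds, J. Amer. Math. Soc. 27 (2014).
\bibitem[Bu]{Bu} N. Budur, Loops and mirrors, arXiv:2611.14110.
\bibitem[CK1]{CK1} I. Ciocan-Fontanine, B. Kim, Wall-crossing in genus zero quasimap theory and mirror maps, arXiv:1304.7056.
\bibitem[CK2]{CK2} I. Ciocan-Fontanine, B. Kim, Big $I$-functions, Adv. Stud. Pure Math. 69 (2016).
\bibitem[CKM]{CKM} I. Ciocan-Fontanine, B. Kim, D. Maulik, Stable quasimaps to GIT quotients, J. Geom. Phys. 75 (2014).
\bibitem[Dr]{Dr} V. Drinfeld, On the Grinberg--Kazhdan formal arc theorem, arXiv:math/0203263.
\bibitem[FL]{FL} B. Feigin, S. Loktev, On generalized Kostka polynomials and the quantum Verlinde rule, Amer. Math. Soc. Transl. 194 (1999).
\bibitem[G1]{G1} A. Givental, Homological geometry I, Selecta Math. 1 (1995).
\bibitem[G2]{G7} A. Givental, Permutation-equivariant quantum K-theory VII. General theory, arXiv:1510.03076.
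\bibitem[G3]{G10} A. Givental, Permutation-equivariant quantum K-theory X. Quantum Hirzebruch--Riemann--Roch in genus 0, SIGMA 16 (2020), 031.
\bibitem[GT]{GT} A. Givental, V. Tonita, The Hirzebruch--Riemann--Roch theorem in true genus-0 quantum K-theory, arXiv:1106.3136.
\bibitem[GK]{GK} M. Grinberg, D. Kazhdan, Versal deformations of formal arcs, Geom. Funct. Anal. 10 (2000).
\bibitem[HL]{HL} D. Halpern-Leistner, Remarks on $\Theta$-stratifications and derived categories, arXiv:1502.03083.
\bibitem[Ir]{Ir} H. Iritani, Quantum D-modules and equivariant Floer theory for free loop spaces, Math. Z. 252 (2006).
\bibitem[Ka]{Ka} S. Kato, Loop structure on equivariant K-theory of semi-infinite flag manifolds, arXiv:1805.01718.
\bibitem[Lee]{Lee} Y.-P. Lee, Quantum K-theory I: Foundations, Duke Math. J. 121 (2004).
\bibitem[LT]{LT} J. Li, G. Tian, Virtual moduli cycles and Gromov--Witten invariants of algebraic varieties, J. Amer. Math. Soc. 11 (1998).
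\bibitem[MR]{MR} E. Mann, M. Robalo, Brane actions, categorification of Gromov--Witten theory and quantum K-theory, arXiv:1505.02964.
\bibitem[Ol]{Ol} M. Olsson, Hom-stacks and restriction of scalars, Duke Math. J. 134 (2006).
\bibitem[Se]{Se} J.-P. Serre, Local Algebra, Springer, 2000.
\bibitem[St]{St} S. Stephens, Strictly semistable quasimaps on the wall, arXiv:2606.13783.
\bibitem[TW]{TW} C. Teleman, C. Woodward, The index formula for the moduli of $G$-bundles on a curve, Ann. of Math. 170 (2009).
\bibitem[Vl]{Vl} Y. Vlassopoulos, Quantum cohomology and Morse theory on the loop space of toric varieties, arXiv:math/0203083.
\bibitem[ZZ]{ZZ} M. Zhang, Y. Zhou, K-theoretic quasimap wall-crossing, arXiv:2012.01401.
\bibitem[Zh]{Zh} Y. Zhou, Quasimap wall-crossing for GIT quotients, Invent. Math. 227 (2022).
\end{thebibliography}

\end{document}
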